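\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sa}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\sS}{\mathsf S}
\newcommand{\ssl}{\mathsf l}
\newcommand{\sy}{\mathsf y}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Intermittent Euler flows up to the Sobolev exponent $2/3$}
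\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In dimensions two and three, and for every $\beta<2/3$, we construct weak solutions of the incompressible Euler equations in $C^0_t(H^\beta\cap L^6)$ which do not conserve kinetic energy. The previous range in three dimensions, due to Buckmaster--Masmoudi--Novack--Vicol and Novack--Vicol, was $\beta<1/2$. The exponent $2/3$ is optimal in two dimensions, and in three dimensions it is optimal among solutions in $C^0_tL^6$. For $\beta<1/2$ the solutions may be taken continuous, which is also optimal. The building blocks are thin closed layers of fast potential flow. They act on the surrounding fluid only through a pressure jump, and they receive their energy along a set of codimension two.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $d\in\{2,3\}$ and $\T^d=(\R/2\pi\Z)^d$. This paper concerns weak solutions $v\in C^0_tL^2$, of zero mean, of the Euler equations
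\begin{equation}\label{eq:Euler}
\partial_tv+\dv(v\otimes v)+\nabla P=0,\qquad \dv v=0 .
\end{equation}
We ask how many derivatives in $L^2$ such a solution can have, uniformly in time, while its kinetic energy fails to be constant.

The known obstruction comes from the rigid side of Onsager's conjecture. Refining \cite{CET}, Cheskidov, Constantin, Friedlander and Shvydkoy \cite{CCFS} proved that energy is conserved on $[0,T]$ if the Littlewood--Paley pieces satisfy $\int_0^T2^j\|\Delta_jv\|_{L^3}^3\,dt\to0$; see \cite{CLNS} for the two-dimensional torus. By the H\"older and Bernstein inequalities, this condition holds in each of the classes
\begin{equation}\label{eq:rigid}
C^0_t(H^{1/2}\cap L^\infty),\qquad C^0_t(H^{2/3}\cap L^6),\qquad C^0_tH^{(d+2)/6}.
\end{equation}

On the flexible side, the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DLS} led to non-conservative solutions in $C^{1/3-}$, constructed by Isett \cite{Isett} for $d=3$ (see also \cite{BDLSV}) and by Giri and Radu \cite{GR} for $d=2$. To exceed $1/3$ on the $L^2$ scale, a solution must be intermittent. For $d=3$, Buckmaster, Masmoudi, Novack and Vicol \cite{BMNV} reached $C^0_tH^\beta$ for all $\beta<1/2$. Novack and Vicol \cite{NV} improved this to $C^0_t(H^\beta\cap L^{(2-2\beta)/(1-2\beta)})$, and Giri, Kwon and Novack \cite{GKN} obtained intermittent solutions satisfying the local energy inequality. A stochastic two-dimensional counterpart of \cite{NV} is the subject of \cite{LZ}. The exponent $1/2$ is identified in \cite{BMNV} as an obstruction for convex integration, and to our knowledge no non-conservative solution was known in $C^0_tH^{1/2}$.

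\begin{theorem}[\bf Main result]\label{thm:main}
Let $d\in\{2,3\}$, $\beta\in(4/9,2/3)$ and $p\in[4,\infty]$ satisfy
\begin{equation}\label{eq:range}
2\beta-1<\frac{9\beta-4}{p}.
\end{equation}
Let $T>0$, and let $v_{\rm start},v_{\rm end}$ be real-analytic divergence-free fields on $\T^d$ of zero mean. Then \eqref{eq:Euler} has a weak solution $v\in C^0(\R;H^\beta\cap L^p(\T^d))$, compactly supported in time, with $v(\cdot,0)=v_{\rm start}$ and $v(\cdot,T)=v_{\rm end}$. If $p=\infty$, then $v$ is continuous.

In particular, one may take $p=6$ and any $\beta<2/3$, or $p=\infty$ and any $\beta<1/2$.
\end{theorem}

Since trigonometric polynomials are dense in $L^2$, the case $p=\infty$ already contains \cite[Theorem 1.1]{NV}.

\begin{remark}[\bf Optimality]
By \eqref{eq:rigid}, $2/3$ is the exact threshold for energy conservation in $C^0_tH^\beta(\T^2)$. In three dimensions, $2/3$ is the exact threshold among solutions in $C^0_tL^6$. In both dimensions, $1/2$ is the exact threshold among continuous solutions. Interpolation places the solutions with $p=6$ in $C^0_tB^{\beta/2}_{3,\infty}$, so they also approach the $L^3$-based Onsager exponent.
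\end{remark}

\begin{remark}[\bf What is not proved]
For $d=3$ and no integrability condition, the natural conjecture is that the threshold is $5/6$. We do not reach it: the range $2/3\le\beta<5/6$ remains open. We also do not claim that \eqref{eq:range} is optimal for $6<p<\infty$, or that our solutions satisfy an energy inequality.
\end{remark}

\subsection{Outline of the proof}
This subsection is heuristic, and no proof depends on it.

If $v\in H^\beta$, the force which the scales below $\ell$ exert on the larger ones has $L^1$ norm at most $C\ell^{2\beta-1}$. To pass $\beta=1/2$, an iteration must therefore replace the force $\dv R$ by one which is smaller in $L^1$. Pipe flows do not achieve this, because the variation of their amplitude along the pipes produces a force as large as the one being removed.

Consider instead a layer of thickness $A^{-2}$ along a closed curve ($d=2$) or a torus ($d=3$), in which the fluid follows geodesics at speed $A\gg1$. Its energy and its stress have order one, but its momentum is only $A^{-1}$. It acts on the ambient fluid through a pressure jump proportional to the curvature, like a surface tension of the opposite sign. We make the flow in the layer potential, which lets us solve the equations there to arbitrary order while the surface is deformed by the ambient flow.

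A stress of size $\Pi$, treated at length scale $\ell$, costs $\int\Pi\,\ell^{-2\beta}dx$ in the squared $H^\beta$ norm. The layer leaves two main errors.
\begin{itemize}
\item Its strength is changed by entraining ambient fluid along an inlet of codimension two. The entrained stream has thickness $A^{-3}$. This leaves a stress $A^2$ on a region of cross-section $A^{-6}$, whose cost is $A^{6\beta-4}$.
\item It is bounded by two vortex sheets. Smoothing them over a width $h$ leaves a stress of order $h$ in a strain of order $1/h$. This stress must be treated at scale $h^{3/2}$, and its cost is of order $h^{2-3\beta}$.
\end{itemize}
Both costs are small exactly when $\beta<2/3$. Lengthening the inlet to $L\gg A^{-3}$ trades $\beta$ for $p$ and gives \eqref{eq:range}.

Layers cannot cross. We therefore first rewrite a general stress, using small temporal correctors, as a sum of stresses carried by disjoint, short-lived tubes. Each tube is then replaced by about $\mu$ nested surfaces, with an error $\mu^{-2}$ at scale $\mu^{-1}$, and each surface is replaced by a fast layer. The parameters $\mu$ and $A$ are the same at every step. The local length and time scales of the flow are recorded in a pair of functions which we call a gauge.

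\subsection{Comparison with existing works}
The Euler--Reynolds iteration is that of \cite{DLS}, and intermittency entered it in \cite{BV}. Following local rather than global scales is a central idea of \cite{BMNV,NV}, where it is implemented by cutoff functions. Our gauge serves the same purpose. Working in a Gevrey class removes the need for mollification, and we use neither pipe flows nor higher order stresses.

Cancelling a stress only on average in time, with a corrector for the oscillating part, is an idea from \cite{CL,GR,BCK}. Bru\`e, Colombo and Kumar \cite{BCK} also use nearly exact Euler flows with a localized source as building blocks, namely moving dipoles; see \cite{NW} for Hill vortices. Steady flows with constant speed on each of a family of nested tori appear in \cite{Gav}. Compactly supported symmetric inverses of the divergence were introduced in this subject in \cite{IO}. Lemma~\ref{lem:KAM} is a finite piece of the classical perturbation theory of invariant tori.

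\section{Inductive bounds and the proof of the main theorem}

\subsection{General notation}
A \emph{subsolution} is a smooth pair $(v,R)$ on $\T^d\times\R$, with $R$ symmetric, such that for some pressure $P$
\begin{equation}\label{eq:ER}
\partial_tv+\dv(v\otimes v)+\nabla P=\dv R,\qquad\dv v=0 .
\end{equation}
The trace of $R$ is not normalized.

The inductive step depends on one small parameter $\eps$. We write \emph{$f=O(M)$ at scales $(r_1,\dots,r_m)$} if, for all multi-indices $\gamma$,
\begin{equation}\label{eq:O}
|\partial^\gamma f|\le C^{1+|\gamma|}(|\gamma|!)^2\,M\prod_ir_i^{-\gamma_i}.
\end{equation}
Thus $O(\cdot)$ always includes all derivatives. The quantities $M$ and $r_i$ may depend on the point. A single stated scale applies to all variables, and the default scale is $1$. The constants in $O(\cdot)$, $\les$ and $\approx$ are independent of $\eps$, of the subsolution and of its gauge. We use the calculus of Lemma~\ref{lem:Gevrey} without further mention.

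The other parameters are
\begin{equation}\label{eq:param}
\sigma=\eps^{N+1},\qquad\mu=\sigma^{-6},\qquad A=\mu^{\mathsf a},\qquad L=A^{-l},\qquad h=A^{-k},
\end{equation}
together with an integer $n$ such that $\eps^n\le h^2$. The exponents are fixed in Section~\ref{sec:param}. In an expression $\mu^C$, the exponent $C$ is an absolute constant; in particular it does not depend on $\mathsf a$ or $n$.

\subsection{Inductive estimates}
Let $\zeta_0=(x_0,t_0)$, and let $X$ be the trajectory of $v$ through $\zeta_0$. The \emph{chart at $\zeta_0$ with scales $(\ell_0,\tau_0)$} and the rescaled fields are
\[
\Psi(x,t)=\bigl(X(t_0+\tau_0t)+\ell_0x,\ t_0+\tau_0t\bigr),\qquad
\tilde v=\frac{\tau_0}{\ell_0}\bigl(v\circ\Psi-\dot X(t_0+\tau_0t)\bigr),\qquad
\tilde R=\frac{\tau_0^2}{\ell_0^2}R\circ\Psi .
\]
The pair $(\tilde v,\tilde R)$ solves \eqref{eq:ER}, the acceleration of the frame being absorbed by the pressure. Since $\tilde v(0,t)=0$, for $\kappa_1,\kappa_2\le1$ we have:
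\begin{equation}\label{eq:shrink}
\text{if $\tilde v=O(1)$ for the scales $(\ell_0,\tau_0)$, then $\tilde v=O(\kappa_2)$ for the scales $(\kappa_1\ell_0,\kappa_2\tau_0)$.}
\end{equation}

\begin{definition}[\bf Gauge]
A \emph{gauge} for $(v,R)$ is a pair of functions $\ell,\tau\colon\T^d\times\R\to(0,1]$, bounded away from zero, with the following property. In the chart at any $\zeta_0$ with scales $(\ell(\zeta_0),\tau(\zeta_0))$, on $\{|x|\le1,|t|\le1\}$, we have $|\partial^\gamma\tilde v|+|\partial^\gamma\tilde R|\le(|\gamma|!)^2$ for all $\gamma$, and $\log\ell\circ\Psi$, $\log\tau\circ\Psi$ are $1$-Lipschitz. The \emph{costs} of the gauge are
\[
\mathcal E=\sup_t\int_{\T^d}\ell^{2-2\beta}\tau^{-2}\,dx,\qquad\mathcal F=\sup_t\|\ell/\tau\|_{L^p(\T^d)} .
\]
\end{definition}

We shall produce gauges from a length $\ssl$, a relative velocity $U$, and a bound $\Pi$ for the stress.

\begin{lemma}\label{lem:control}
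Let $\ssl,U,\Pi$ be functions bounded above and away from zero, with $\Pi\le U^2$ and $\ssl\le\min(1,U)$. Suppose that in the chart at any $\zeta_0$ with scales $(\ssl,\ssl/U)(\zeta_0)$, on a cylinder of size $\approx1$, we have $\tilde v=O(1)$ and $R\circ\Psi=O(\Pi(\zeta_0))$, and the logarithms of $\ssl,U,\Pi$ have Lipschitz constants $\les1$. Then for some $c\approx1$ the functions $\ell=c\,\ssl\sqrt\Pi/U$ and $\tau=c^2\ssl/U$ form a gauge, and
\begin{equation}\label{eq:density}
\ell^{2-2\beta}\tau^{-2}\approx\ssl^{-2\beta}U^{2\beta}\Pi^{1-\beta},\qquad\ell/\tau\approx\sqrt\Pi .
\end{equation}
\end{lemma}

\begin{proof}
In the new chart, $\tilde v$ and $\tilde R$ are $O(c^2)$ at scale $1/c$; for $\tilde v$ use $\tilde v(0,t)=0$ as in \eqref{eq:shrink}. The Lipschitz constants are $\les c$. Take $c$ small.
\end{proof}

\subsection{Main inductive proposition}
\begin{proposition}\label{prop:main}
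Assume \eqref{eq:range}. There is $C_*=C_*(d,\beta,p)$ such that the following holds. Let $(v,R)$ be a subsolution with a gauge $(\ell,\tau)$, and let $R$ be compactly supported in time. Then there is a subsolution $(v',R')$ with a gauge $(\ell',\tau')$ such that
\[
\mathcal E'\le\tfrac12\mathcal E,\qquad\mathcal F'\le\tfrac12\mathcal F,\qquad\tau'\le\tfrac12\tau,\qquad
|v'-v|\le C_*\ell/\tau,\qquad|\nabla(v'-v)|\le C_*/\tau .
\]
Both $v'-v$ and $R'$ vanish at all times whose distance to the time support of $R$ exceeds $\sup\tau$.
\end{proposition}

The proof occupies Sections~\ref{sec:blocks}--\ref{sec:param}.

\subsection{Proof of the main theorem}
By the abstract Cauchy--Kovalevskaya theorem \cite{Nishida}, \eqref{eq:Euler} has solutions which are analytic in $(x,t)$ near $t=0$ and $t=T$ and take the values $v_{\rm start}$ and $v_{\rm end}$ there. Multiply them by Gevrey cutoffs in time, equal to $1$ near $0$ and $T$ respectively and with disjoint supports, and call the sum $v_0$. Let $R_0$ be the usual symmetric inverse divergence on $\T^d$ of the Leray projection of $\partial_tv_0+\dv(v_0\otimes v_0)$. Then $R_0$ has compact support in time and vanishes near $t=0$ and $t=T$. Lemma~\ref{lem:control}, with $U=\Pi=1$ and a small constant $\ssl$, gives a constant gauge. We take $\tau_0$ so small that the time support of $R_0$ is at distance more than $2\tau_0$ from $\{0,T\}$.

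Proposition~\ref{prop:main} yields subsolutions $(v_q,R_q)$ with $\mathcal E_q\le2^{-q}\mathcal E_0$, $\mathcal F_q\le2^{-q}\mathcal F_0$ and $\tau_q\le2^{-q}\tau_0$. The $v_q$ have a common compact support in time, and they agree with $v_0$ at $t=0$ and $t=T$.

Let $u=v_{q+1}-v_q$, so that $\|u\|_{L^p}\le C_*\mathcal F_q$. To estimate $\iint|u(x)-u(x')|^2|x-x'|^{-d-2\beta}$, we split the integral. Where $|x-x'|\le\ell_q(x)$, we have $|u(x)-u(x')|\les C_*|x-x'|/\tau_q(x)$. Where $|x-x'|>\ell_q(x)$, we also have $\ell_q(x')\le2|x-x'|$, because $\ell_q$ is $1$-Lipschitz in space; there we estimate $u(x)$ and $u(x')$ separately. The result is
\[
\|u\|_{H^\beta}^2\les\int\bigl(|u|^2\ell_q^{-2\beta}+C_*^2\ell_q^{2-2\beta}\tau_q^{-2}\bigr)\,dx\les C_*^2\,\mathcal E_q .
\]
Hence $v_q$ converges in $C^0_t(H^\beta\cap L^p)$, and uniformly if $p=\infty$. Since $\|R_q\|_{L^1}\les\int\ell_q^2\tau_q^{-2}\le\mathcal E_q\to0$, the limit solves \eqref{eq:Euler}. Its mean is constant in time, hence zero. \qed

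\section{Building blocks}\label{sec:blocks}

Angular variables $\theta$ range over $\Sa=(\R/\Z)^{d-1}$. When $d=2$, all references to $\theta_2$ should be ignored. The reference cylinder is $\Q=\{|x|\le\frac1{10},\,|t|\le\frac9{10}\}$. Fix a nonzero function $\psi(c)\ge0$ with $\psi=O(1)$, supported in $(-\frac12,\frac12)$.

\begin{lemma}[\bf Reference tubes]\label{lem:tubes}
Let $\omega=1$ if $d=2$, and $\omega=(1,\omega_2)$ with a suitable Diophantine number $\omega_2$ if $d=3$. There are finitely many analytic embeddings $\X^0_\alpha\colon\Sa\times[-1,1]\to\{|x|<\frac1{20}\}$, with disjoint images, such that:
\begin{enumerate}
\item On each surface $\{c=\mathrm{const}\}$, the field $e^0=\omega\cdot\partial_\theta\X_\alpha^0$ has constant length, and its dual one-form $\varphi^0$ is closed.
\item The matrices $\bar K_\alpha=\int\psi\,e^0\otimes e^0\,d\theta\,dc$ span the symmetric matrices, and $\Id=\sum_\alpha t_\alpha\bar K_\alpha$ with all $t_\alpha>0$.
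\end{enumerate}
\end{lemma}

\begin{proof}
We first find one tube satisfying (1) whose matrix $\bar K$ is not a multiple of $\Id$. For $d=2$, take dilates of an elongated ellipse, parametrized proportionally to arclength.

For $d=3$, take the tori of revolution whose meridians are circles of radius $1+c/10$ centered at distance $2$ from the axis. Let $\mathsf r$ be the distance to the axis, $\mathsf s$ the arclength on a meridian, and $\phi$ the azimuth. For $0<\mathsf k<\frac12$, the form $\mathsf k\,d\phi+(1-\mathsf k^2/\mathsf r^2)^{1/2}d\mathsf s$ is closed and has unit length. Its dual field is $\dot{\mathsf s}=(1-\mathsf k^2/\mathsf r^2)^{1/2}$, $\dot\phi=\mathsf k/\mathsf r^2$. The rotation number of this field is analytic in $(\mathsf k,c)$, vanishes at $\mathsf k=0$, and has positive $\mathsf k$-derivative. So for a small Diophantine $\omega_2>0$ there is an analytic $\mathsf k(c)$ which makes it equal to $\omega_2$. Let $\theta_1$ be the time since crossing the outer equator, divided by the return time. Let $\theta_2$ be $\phi/2\pi$ minus the periodic function of $\theta_1$ which makes $\dot\theta_2=\omega_2\dot\theta_1$. Then (1) holds. As $\omega_2\to0$, the axial entry of $\bar K$ tends to half its trace, so $\bar K$ is not a multiple of $\Id$.

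Rotations act irreducibly on traceless symmetric matrices, and the average of $\bar K$ over all rotations is a positive multiple of $\Id$. Hence $\Id$ is interior to the convex cone generated by the rotations of $\bar K$, and so to the cone generated by finitely many of them. Shrink and translate the corresponding tubes to make them disjoint.
\end{proof}

Let $V=O(\eps)$ be a divergence-free field on $\Q$. Let $\X(\theta,c,t)$ be one of the reference tubes transported by $V$ from time $0$, and write $dx=J\,d\theta\,dc$; the Jacobian $J$ does not depend on $t$. A field $e$ tangent to the surfaces $\{c=\mathrm{const}\}$ is identified both with its $\theta$-components and with a vector in $\R^d$. We put $\partial_e=e\cdot\partial_\theta$.

\begin{lemma}[\bf Deformed tubes]\label{lem:KAM}
There are functions $\phi=O(\eps)$ and $m=1+O(\eps)$ of $(\theta,c,t)$, with $\int m\,d\theta=1$, such that the tangent field $e$ dual to $\varphi=\varphi^0+d_\theta\phi$ satisfies
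\begin{equation}\label{eq:KAM}
\partial_\theta|e|^2=O(\eps^n),\qquad\dv_\theta(me)=O(\eps^n).
\end{equation}
\end{lemma}

\begin{proof}
The metric of each surface differs from the reference metric by $O(\eps)$. Hence $|e|^2=|e^0|^2+2\omega\cdot\partial_\theta\phi+\mathcal H(\phi)$. Here $\mathcal H(0)=O(\eps)$, and changing $\phi=O(\eps)$ by $O(M)$ changes $\mathcal H(\phi)$ by $O(\eps M)$. Starting from $0$, iterate $n$ times the map $\phi\mapsto-\frac12(\omega\cdot\partial_\theta)^{-1}(\mathcal H(\phi)-\int\mathcal H(\phi)\,d\theta)$, using Lemma~\ref{lem:divisors}. This gives the first estimate. For the second, iterate $m\mapsto1-(\omega\cdot\partial_\theta)^{-1}\dv_\theta(m(e-\omega))$, noting that $e-\omega=O(\eps)$.
\end{proof}

Since $\varphi$ is closed, the tangential part of $\partial_ee$ is the surface gradient of $\frac12|e|^2$, which is $O(\eps^n)$. We next compare the smooth stress of a tube with a stress carried by the surfaces $c=c_i:=i/\mu$. Those with $|c_i|\le\frac12$ are called \emph{sheets}.

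\begin{lemma}[\bf From tubes to sheets]\label{lem:stair}
There is a smooth symmetric tensor $\K=\K_\alpha[V]$, supported in the tube, such that
\begin{equation}\label{eq:stair}
\dv\K=\dv\Bigl(\sum_i\frac{\psi(c_i)}{\mu J}\,m\,e\otimes e\;\delta(c-c_i)+P_*\Id-R_*-R_{**}\Bigr).
\end{equation}
The terms $P_*,R_*,R_{**}$ are supported in the tube and are smooth up to either side of each sheet. The symmetric tensors satisfy $R_*=O(\mu^{-2})$ and $R_{**}=O(\eps^n)$ at scales $(1,\mu^{-1},1)$ in $(\theta,c,t)$, and $R_*$ vanishes on the sheets. Moreover,
\begin{equation}\label{eq:Kdep}
\K_\alpha[V]=K^0_\alpha(x)+O(\eps),\qquad\int K^0_\alpha\,dx=\bar K_\alpha,\qquad\K_\alpha[V]-\K_\alpha[V']=O(M)\ \text{ if }\ V-V'=O(M),
\end{equation}
with $K^0_\alpha$ independent of $V$. The bounds \eqref{eq:Kdep} include derivatives in any parameters on which $V,V'$ depend.
\end{lemma}

\begin{proof}
Let $K=\psi J^{-1}m\,e\otimes e$. By \eqref{eq:KAM},
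\[
f:=\dv K=\psi J^{-1}\bigl(m\,\partial_ee+\dv_\theta(me)\,e\bigr)=g\nabla c+f',\qquad g=O(1),\quad f'=O(\eps^n).
\]
Let $B_1(z)=\frac12-\{z\}$, and let $B_{j+1}$ be the periodic primitive of $B_j$ with zero mean. The singular tensor in \eqref{eq:stair} is $K\,(1+B_1'(\mu c))$. Since $K\nabla c=0$, its divergence is $f+fB_1'(\mu c)$.

For a vector $\mathsf f$, let
\[
\mathcal A\mathsf f=\frac{\mathsf f\otimes\nabla c+\nabla c\otimes\mathsf f}{|\nabla c|^2}-\frac{(\mathsf f\cdot\nabla c)\,\nabla c\otimes\nabla c}{|\nabla c|^4},
\]
so that $(\mathcal A\mathsf f)\nabla c=\mathsf f$. Put $S_1=g\,\Id+\mathcal Af'$ and $S_{j+1}=-\mathcal A\dv S_j$. A telescoping sum gives
\[
fB_1'(\mu c)=\dv\sum_{j=1}^n\mu^{-j}B_j(\mu c)S_j-F,\qquad F:=\mu^{-n}B_n(\mu c)\dv S_n .
\]
By this identity, $F$ is the divergence of a compactly supported symmetric tensor-valued measure, so it has zero total force and torque. Let $\mathcal R$ be the operator of Lemma~\ref{lem:antidiv}, with a fixed profile $\mathsf b(c)$ supported in $(-\frac12,\frac12)$. Then $\mathcal RF=O(\mu^{1-n})=O(\eps^n)$ at the stated scales. Identity \eqref{eq:stair} holds with
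\begin{align*}
\K&=K+\sum_{j=2}^n\mu^{-j}B_j(0)S_j,&P_*&=-\mu^{-1}B_1(\mu c)\,g,\\
R_*&=\sum_{j=2}^n\mu^{-j}\bigl(B_j(\mu c)-B_j(0)\bigr)S_j,&R_{**}&=\mu^{-1}B_1(\mu c)\,\mathcal Af'-\mathcal RF .
\end{align*}
Let $K^0_\alpha$ be the value of $K$ for $V=0$. Then \eqref{eq:Kdep} holds because $\K$ is obtained from $V$ by a bounded number of the operations in Lemmas~\ref{lem:Gevrey} and~\ref{lem:divisors}(1).
\end{proof}

\section{Placement of the building blocks}\label{sec:place}

Choose $\varpi\in\R^d$ with $\dist(\varpi,\Z^d)>\frac14$ and $\dist(j\cdot\varpi,\Z)\gtrsim|j|^{-d-1}$ for $j\in\Z^d\setminus\{0\}$. Let
\[
\mathcal L=\{(j+i\varpi,\,i):j\in\Z^d,\ i\in\Z\}\subset\R^{d+1}.
\]
The translates of $\Q$ by $\mathcal L$ are at distance at least $\frac1{20}$ from one another. Let $\vartheta(t)$ be the function $\exp(-1/(\frac9{16}-t^2))\mathbf 1_{|t|<3/4}$ divided by the sum of its integer translates. Then $\sum_i\vartheta(t-i)=1$.

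A \emph{unit of size $s$} is a cylinder $\zeta_0+s\Q$ with $\zeta_0\in s\mathcal L$, together with weights $\Theta_\alpha(t)\ge0$. Its \emph{unit coordinates} $\xi\in\Q$ are given by $\zeta=\zeta_0+s\xi$. This change of variables preserves \eqref{eq:ER} and leaves the values of velocity and stress unchanged. For a velocity field $V$, the \emph{stress of the unit} is $-\sum_\alpha\Theta_\alpha\K_\alpha[V]$, computed in unit coordinates. The weights will always satisfy, in unit coordinates,
\begin{equation}\label{eq:weights}
\Theta_\alpha=O(\eps),\qquad\supp\Theta_\alpha\subset[-\tfrac34,\tfrac34],\qquad|\partial_t^j\Theta_\alpha|\le C_{j,\mathsf K}\,\Theta_\alpha^{1-1/\mathsf K}\quad\text{for all }j,\mathsf K\ge1 .
\end{equation}

\begin{lemma}[\bf Replacing a stress by units]\label{lem:lattice}
Let $G$ be a compactly supported symmetric tensor on $\R^{d+1}$, and let $\mathcal U$ be the $\kappa$-neighborhood of its support. Let $V$ be divergence-free, and suppose that $V,G=O(\eps)$ at scale $\kappa$ on $\mathcal U$. Let $s\approx\eps\kappa$. Then there are a divergence-free $z=O(\eps)$ and a symmetric $E=O(\eps^n)$, both at scale $s$, a function $q$, and finitely many units of size $s$, all supported in $\mathcal U$, such that
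\begin{equation}\label{eq:lattice}
\partial_tz+\dv(V\otimes z+z\otimes V+z\otimes z+G)+\nabla q=\dv\Bigl(E-\sum_{\rm units}\sum_\alpha\Theta_\alpha\K_\alpha[V+z]\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
A \emph{symbol} is a function $f(\zeta,\xi)$ which is $\mathcal L$-periodic in $\xi=(\xi',\xi_0)\in\R^d\times\R$. It represents the function $f(\zeta,\zeta/s)$. All bounds on symbols are at scale $\kappa$ in $\zeta$ and scale $1$ in $\xi$. The operator $s\partial$ acts on symbols as $\tilde\partial=\partial_\xi+s\partial_\zeta$, and the second summand gains a factor $\eps$.

For a symmetric symbol $\mathsf w$, set $W=s^3\mathsf w(\zeta,\zeta/s)$ and
\[
z=\dv\bigl(\Delta W-(\dv\dv W)\,\Id\bigr).
\]
Then $\dv z=0$, and $\partial_tz$ equals $\dv(\Delta\partial_tW)$ up to a gradient. The symbol of $z$, also denoted $z$, is a cubic expression in $\tilde\partial$ applied to $\mathsf w$. For every $\zeta_0$ put
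\[
V_{\zeta_0}(\xi)=V(\zeta_0+s\xi)+z(\zeta_0+s\xi,\xi),\qquad\xi\in\Q .
\]
This field is divergence-free. When $\zeta_0\in s\mathcal L$, it is $V+z$ in unit coordinates.

Given functions $\Theta'_\alpha(\zeta_0,\xi_0)$ which are $1$-periodic in $\xi_0$, define
\[
\mathsf T(\zeta_0,\xi)=\vartheta(\xi_0)\sum_\alpha\Theta'_\alpha(\zeta_0,\xi_0)\,\K_\alpha[V_{\zeta_0}](\xi),\qquad
\mathsf T^\sharp(\zeta,\xi)=\sum_{\lambda\in\mathcal L}\mathsf T\bigl(\zeta-s(\xi-\lambda),\,\xi-\lambda\bigr).
\]
Then $\mathsf T^\sharp$ is a symbol. It represents $\sum_{\rm units}\sum_\alpha\Theta_\alpha\K_\alpha[V+z]$, where the unit centered at $\zeta_0$ has weights $\Theta_\alpha=\vartheta\,\Theta_\alpha'(\zeta_0,\cdot)$. So it suffices to find $\mathsf w$, $\Theta'_\alpha$ and a scalar $q'$ for which the symbol
\[
E=G+\tilde\Delta\tilde\partial_t\mathsf w+V\otimes z+z\otimes V+z\otimes z+\mathsf T^\sharp-q'\Id
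\]
is $O(\eps^n)$.

We start from $\mathsf w=0$, $\Theta'_\alpha=0$, $q'=0$, for which $E=G=O(\eps)$. Suppose that $\mathsf w,\Theta'_\alpha=O(\eps)$ and $E=O(\eps^j)$, and that all of these are supported within distance $j\kappa/(2n)$ of $\supp G$ in the variable $\zeta$. Let $\chi_j(\zeta)\ge0$ be a cutoff at scale $\kappa$ which equals $1$ on this set and is supported in its $\kappa/(4n)$-neighborhood. Let $\bar E(\zeta,\xi_0)$ be the mean of $E$ in $\xi'$; it is $1$-periodic in $\xi_0$. By Lemma~\ref{lem:tubes} there are linear forms $\mathsf t_\alpha$ with $S=\sum_\alpha\mathsf t_\alpha(S)\bar K_\alpha$ for all symmetric $S$. For a large constant $C_j$, choose the increments
\[
\delta q'=C_j\eps^j\chi_j,\qquad\delta\Theta'_\alpha=\chi_j\bigl(C_j\eps^jt_\alpha-\mathsf t_\alpha(\bar E)\bigr).
\]
The last bracket is $O(\eps^j)$ and is at least $\eps^j$. Since the translates of $\vartheta$ sum to one, the symbol
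\[
E^\circ=E-\delta q'\,\Id+\sum_{\lambda\in\mathcal L}\sum_\alpha\vartheta(\xi_0-\lambda_0)\,\delta\Theta'_\alpha(\zeta,\xi_0)\,K^0_\alpha(\xi'-\lambda')
\]
has zero mean in $\xi'$. By Lemma~\ref{lem:divisors}(1) we can solve $\Delta_{\xi'}\partial_{\xi_0}\delta\mathsf w=-E^\circ$ with $\delta\mathsf w=O(\eps^j)$.

After these increments are added, each remaining term of $E$ is the product of a factor $O(\eps^j)$ and a factor $O(\eps)$. The second factor is one of the following: the operator $s\partial_\zeta$; the shift $s(\xi-\lambda)$ in $\mathsf T^\sharp$; the fields $V$ or $z$; the difference $\K_\alpha-K^0_\alpha$; or the old weight $\Theta'_\alpha$, which multiplies the change of $\K_\alpha$ bounded in \eqref{eq:Kdep}. Hence $E=O(\eps^{j+1})$. The supports have grown by at most $\kappa/(4n)+Cs$, so the induction continues up to $j=n$.

Finally, $\Theta'_\alpha$ is a sum of terms $\eps^j\chi_j(\zeta_0)$ times $O(1)$ functions which are at least $1$. Thus $|\partial_{\xi_0}^i\Theta'_\alpha|\le C_i\Theta'_\alpha$. Together with $|\partial^i\vartheta|\le C_{i,\mathsf K}\vartheta^{1-1/\mathsf K}$, this gives \eqref{eq:weights}. Units with zero weights are discarded.
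\end{proof}

Now let $(v,R)$ and $(\ell,\tau)$ be as in Proposition~\ref{prop:main}. A \emph{cell chart} is the chart at a point $\zeta$ with scales $(\ell(\zeta),\eps\tau(\zeta))$. In it, $\tilde v=O(\eps)$ and $\tilde R=O(\eps^2)$ by \eqref{eq:shrink}. Where two cell charts overlap, their scales are comparable, and the transition map has the form $(x,t)\mapsto(a_1x+X(t),a_2t+a_3)$ with $a_1,a_2\approx1$ and $\dot X=O(\eps)$. The bounds below therefore do not depend on which cell chart is used.

\begin{proposition}\label{prop:units}
There are an absolute integer $N$, a smooth velocity $V$, and finitely many disjoint units, each of size $\eps^j$ in some cell chart with $1\le j\le N$, such that $V$ solves \eqref{eq:ER} with stress equal to $E$ plus the stresses of the units. In cell charts, $V=O(\eps)$ and $E=O(\eps^n)$ at scale $\eps^N$. On each unit, the same bounds hold at scale $1$ in unit coordinates. The units and the supports of $V-v$ and $E$ lie within time $\sup\tau$ of the time support of $R$.
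\end{proposition}

\begin{proof}
Let $Q_\zeta(\rho)$ be the image of $\{|x|\le\rho,|t|\le\rho\}$ under the cell chart at $\zeta$. By the Lipschitz property of the gauge, there is an absolute $\rho_0$ such that, for $\rho\le\rho_0$, two intersecting cylinders $Q_\zeta(\rho)$ and $Q_{\zeta'}(\rho)$ have comparable volumes and satisfy $Q_{\zeta'}(\rho)\subset Q_\zeta(5\rho)$. Take a maximal disjoint family $Q_i(\rho_0/20)$. Then the $Q_i(\rho_0/4)$ cover space-time. By volume, each $Q_i(\rho_0)$ meets fewer than $N$ others, with $N$ absolute. Color the indices with $1,\dots,N$ so that the cylinders $Q_i(\rho_0)$ of one color are disjoint. Let $\chi_i=O(1)$ equal $1$ on $Q_i(\rho_0/4)$ and be supported in $Q_i(\rho_0/2)$.

We treat the colors in turn, keeping the following properties. After round $j$, the stress is the sum of three parts: the remainder $R^{(j)}=R\prod(1-\chi_i)$, with the product over colors at most $j$; the stresses of a family of units at mutual distances $\gtrsim\eps^j$; and an error $O(\eps^n)$. The velocity and the first two parts are $O(\eps)$. All these bounds are at scale $\eps^j$. For $j=0$ there are no units and no error.

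In round $j$, for each $i$ of color $j$, we \emph{absorb} the existing units which meet $Q_i(3\rho_0/4)$. Let $G_i$ be $\chi_iR^{(j-1)}$ plus the stresses of these units, and remove them from the family. Take $\kappa=c\,\eps^{j-1}$ with $c\approx1$ small. Then the $2\kappa$-neighborhood of $\supp G_i$ lies in $Q_i(\rho_0)$ and misses every unit which was not absorbed. Apply Lemma~\ref{lem:lattice} in the chart of $Q_i$, with $G=G_i$ and $s=\eps^j$, and add $z$ to the velocity. By \eqref{eq:lattice}, this replaces $G_i$ by new units and an error $O(\eps^n)$. On the retained units nothing has changed, so their stresses keep their form. The stated properties follow.

After round $N$ the remainder vanishes. A surviving unit from round $j$ meets only correctors and errors from rounds at most $j$, which gives the bounds in unit coordinates. Each round enlarges the time support by at most $2\eps\sup\tau$.
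\end{proof}

\section{Fast layers}\label{sec:layer}

Fix a unit of Proposition~\ref{prop:units}, and work in its unit coordinates. We rewrite its stress using \eqref{eq:stair}, and treat each sheet separately.

Near a sheet $c=c_i$, replace $c$ by $y=\int_{c_i}^cJ\,dc'$. Then $(\theta,y)$ are material coordinates for $V$, and $dx=d\theta\,dy$. Choose $w\approx\mu^{-1}$ so that the \emph{collars} $\{|y|\le10w\}$ of the different sheets are disjoint and lie in the tubes. In a collar we have, in the sense of distributions,
\begin{equation}\label{eq:sheet}
\partial_tV+\dv\bigl(V\otimes V+\sS+\Theta\,m\,e\otimes e\;\delta(y)\bigr)=0,\qquad\sS=P\,\Id-R^\circ .
\end{equation}
Here $\Theta=\Theta_\alpha\psi(c_i)/\mu$ satisfies \eqref{eq:weights}, the pressure $P$ includes $\Theta_\alpha P_*$, and $R^\circ=E+\Theta_\alpha(R_*+R_{**})$. On each side of the sheet,
\begin{equation}\label{eq:Rcirc}
R^\circ=y\,O(\mu^{-1})+O(\eps^n)\quad\text{at scales $(1,w,1)$ in $(\theta,y,t)$}.
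\end{equation}
For $|t|\ge\frac34$, the tensor $\sS$ is smooth and $R^\circ=O(\eps^n)$ at scale $1$.

Let $D_t$ denote the time derivative at fixed $(\theta,y)$. A field $u=u^\theta\cdot\partial_\theta\X+u^y\partial_y\X$ has divergence $\dv_\theta u^\theta+\partial_yu^y$. The acceleration of $V+u$ is $D_tV+\mathcal N(u)$, where
\[
\mathcal N(u)=D_tu+u\cdot\nabla V+u\cdot\nabla u .
\]

The layer will occupy $0\le y\le\eta(\theta,t)$, and its inlet will be at $\theta_1=0$. The distance to the inlet and the width over which the outer boundary is smoothed are
\[
r=(\sin^2\pi\theta_1+L^2)^{1/2},\qquad\varrho=h+A^{-3}(L/r)^k .
\]
To state the estimates, put $\mathsf d(t)=20w\,(|t|-\frac45)_+$ and
\begin{gather*}
a=h+\mathsf d+\dist(y,[0,\eta]),\qquad\sy=h+\mathsf d+\dist(y,\{0,\eta\}),\qquad\hat r=r+\sy,\qquad\hat\varrho=h+A^{-3}(L/\hat r)^k,\\
U_*^2=\mu^{C_0}\Bigl(\frac{A^2\hat\varrho}{a+\hat\varrho}+\frac1{A\hat r}\Bigr),
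\end{gather*}
where $C_0$ is a large absolute constant.

\begin{proposition}\label{prop:layer}
There is a function $\eta\ge h/2$, equal to $h$ for $|t|\ge\frac34$, with $\eta=O(A^{-2})$ and $\partial_\theta\eta=O(1)$ at scales $(r,1,1)$ in $(\theta_1,\theta_2,t)$, for which the following holds. In the collar there is a smooth solution $(V+u,P',R')$ of \eqref{eq:ER} which equals $(V,P,R^\circ)$ outside
\[
\mathcal W=\{-h\le y\le\eta+2wr,\ |t|\le\tfrac45\}.
\]
Throughout the collar, at scale $\sy$ in $(\theta,y)$ and scale $\mu\sy$ in $t$,
\begin{equation}\label{eq:layerbounds}
u=O(U_*),\qquad R'=O\bigl(\mu^{-1}a+U_*^2\,a/\hat r\bigr).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: the pressure jump.} Off the sheet, $D_tV+\dv\sS=0$. Hence $\nabla P=O(1)$ at scales $(1,w,1)$. Let $P^\pm$ be the traces of $P$ on $y=0^\pm$. The singular part of \eqref{eq:sheet} reads
\[
(\sS^+-\sS^-)\nabla y+\Theta\bigl(m\,\partial_ee+\dv_\theta(me)\,e\bigr)=0 .
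\]
Take the scalar product with $\partial_y\X$ and use \eqref{eq:KAM} and \eqref{eq:Rcirc}. This gives
\begin{equation}\label{eq:jump}
P^+-P^-=-\Theta m\varkappa+O(\eps^n),\qquad\varkappa:=\partial_ee\cdot\partial_y\X .
\end{equation}
After subtracting a function of $t$ from $P$, we have $P^\pm=O(1)$.

\textbf{Step 2: a fast potential flow.} We look for a multivalued function $\Phi_0(\theta,t)$ with $d_\theta\Phi_0=A\varphi+d_\theta\phi_1$ and $\phi_1$ periodic. Its periods are those of $A\varphi^0$. They do not depend on $t$, so $\partial_t\Phi_0$ is single-valued. Let $V^\flat$ be the one-form dual to the tangential part of $V$. We require that, for some function $\mathsf c(t)$,
\begin{equation}\label{eq:HJ}
\partial_t\Phi_0+\tfrac12|d_\theta\Phi_0-V^\flat|^2-\tfrac12|V|^2+P^-=\mathsf c(t)+O(A^2\eps^n).
\end{equation}
By \eqref{eq:KAM}, the left side divided by $A$ is a function of $t$ plus $O(A\eps^n)+\omega\cdot\partial_\theta\phi_1+\mathcal H(\phi_1)$. Here $\mathcal H(0)=O(1)$. Changing $\phi_1=O(1)$ by $O(M)$ changes $\mathcal H$ by $O(\eps M)$, since $e-\omega=O(\eps)$ and $A^{-1}\le\eps$. The iteration in Lemma~\ref{lem:KAM} therefore gives $\phi_1=O(1)$ satisfying \eqref{eq:HJ}.

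Extend $\Phi_0$ to $\Phi=\Phi_0+\sum_{j=1}^{n+1}\Phi_j(\theta,t)\,y^j$. Choose $\Phi_1$ so that $\nabla\Phi-V$ is tangent to the sheet. The sheet is non-characteristic for $\Delta$, so the remaining coefficients can be chosen recursively to make $\Delta\Phi=y^nO(A)$. Define
\[
u_f=\nabla\Phi-V,\qquad P_f=\mathsf c(t)-D_t\Phi-\tfrac12|u_f|^2+\tfrac12|V|^2 .
\]
Bernoulli's identity gives, exactly,
\begin{equation}\label{eq:Bern}
D_tV+\mathcal N(u_f)+\nabla P_f=0 .
\end{equation}
At scale $1$ we have
\begin{equation}\label{eq:uf}
u_f^\theta=Ae+O(1)+y\,O(A),\qquad u_f^y=y\,O(A),\qquad\dv u_f=y^nO(A).
\end{equation}
By \eqref{eq:HJ}, \eqref{eq:Bern} and \eqref{eq:uf},
\begin{equation}\label{eq:Pf}
P_f=P^-+O(A^2\eps^n)-y\bigl(A^2\varkappa+O(A)\bigr)+y^2O(A^2).
\end{equation}

\textbf{Step 3: the thickness.} In this step the scales are $(r,1,1)$ in $(\theta_1,\theta_2,t)$. Let $b(\theta_1)=O(1/L)$ have integral one and be supported in $|\theta_1|\le L$. We find $\nu(\theta,t)$, with $\int\nu\,d\theta=\Theta$, such that
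\begin{equation}\label{eq:kin}
A^{-2}\partial_t\nu+\dv_\theta\int_0^{A^{-2}\nu}u_f^\theta\,dy=A^{-2}\dot\Theta\,b+O(\eps^n/r).
\end{equation}
This says that the outer boundary is a material surface, except at the inlet.

By \eqref{eq:uf}, the integral in \eqref{eq:kin} is $A^{-1}\nu e+A^{-2}\mathcal I(\theta,t,\nu)$, where $\mathcal I=O(1)$ and $\mathcal I(\theta,t,0)=0$. So we need to make small the defect
\[
\mathcal D(\nu)=\dv_\theta(\nu e)+A^{-1}\bigl(\partial_t\nu+\dv_\theta\mathcal I(\theta,t,\nu)-\dot\Theta\,b\bigr),
\]
which has zero mean. We have $\mathcal D(\Theta m)=O(A^{-1}/r)$. If $\mathcal D(\nu)=O(M/r)$, replace $\nu$ by $\nu-(\omega\cdot\partial_\theta)^{-1}\mathcal D(\nu)$. By Lemma~\ref{lem:divisors}(2), this changes $\nu$ by $O(M\log A)$, and the new defect is $O(\eps M\log A/r)=O(\eps^{1/2}M/r)$. After $2n$ steps we obtain \eqref{eq:kin} and
\begin{equation}\label{eq:nu}
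\nu=\Theta m+O(A^{-1}\log A).
\end{equation}

The iteration is local in $t$, involves at most $2n$ time derivatives, and each of its terms contains $\Theta$ or a derivative of $\Theta$ as a factor. Repeating the estimates at a fixed time and using \eqref{eq:weights}, we get for every $\mathsf K$
\[
|\nu-\Theta m|\les A^{-1/2}\sum_{j\le2n}|\partial_t^j\Theta|\les A^{-1/2}\Theta^{1-1/\mathsf K}.
\]
Since $m\ge\frac12$, Young's inequality gives $\nu\ge-CA^{-\mathsf K/2}$. This is at least $-h$ if $\mathsf K>2k$. We set
\[
\eta=A^{-2}\nu+h,\qquad Y=y-\eta .
\]
The claims on $\eta$ follow from \eqref{eq:nu} and $L\ge\mu A^{-3}$. By \eqref{eq:jump}, \eqref{eq:Pf}, \eqref{eq:nu} and \eqref{eq:Rcirc}, the terms $\Theta m\varkappa$ cancel in the mismatch at the outer boundary:
\begin{equation}\label{eq:mismatch}
\mathsf M:=(P_f\Id-\sS)\big|_{y=\eta}=O(\mu A^{-1}).
\end{equation}

\textbf{Step 4: velocity and pressure.} Let $H=O(1)$ be a step function, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
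\[
H_1=H(1+y/h),\qquad H_2=H(Y/\varrho),\qquad H_3=H(Y/(wr)-1),\qquad\mathsf b=\partial_yH_3 .
\]
The profile $\mathsf b$ has $\int\mathsf b\,dy=1$ and is supported in the \emph{band} $wr\le Y\le2wr$. The band lies above $Y=\varrho$. By \eqref{eq:kin},
\[
f_0:=\dv_\theta\int(H_1-H_2)\,u_f^\theta\,dy=O(A^{-2}/r).
\]
With the operator $\mathcal G$ of Section~\ref{sec:antidiv}, define
\begin{equation}\label{eq:u}
u^\theta=(H_1-H_2)\,u_f^\theta-\mathsf b\,\mathcal Gf_0,\qquad u^y=-\int_{-\infty}^y\dv_\theta u^\theta\,dy' .
\end{equation}
This field is smooth and divergence-free. It vanishes for $y\le-h$ and, since $\dv_\theta\int u^\theta dy=0$, for $Y\ge2wr$. In particular its total momentum is zero. Its angular momentum is $O(\mu^CA^{-1})$. We cancel the latter by adding to $u$ a field $\mathsf A(t)(x-x_*)\,\chi(|x-x_*|/w)$. Here $\mathsf A=O(\mu^CA^{-1})$ is antisymmetric, and $\chi$ is a bump which confines the field to the band, near the material point $x_*$ with $\theta_1=\frac12$, $\theta_2=0$, $y=\frac32w$. The added field is divergence-free.

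Next define
\[
\sS'=(1-H_1)\,\sS+(H_1-H_2)\,P_f\Id+H_2\bigl(\sS+(1-H_3)\mathsf M\bigr).
\]
This tensor is smooth, and $\sS'=P'\Id-R^\flat$ for a scalar $P'$, where
\[
R^\flat=(1-H_1)R^\circ+H_2\bigl(R^\circ-(1-H_3)R^\circ|_{y=\eta}\bigr).
\]
The remaining force is $F=D_tV+\mathcal N(u)+\dv\sS'$. It is supported in $-h\le y\le\eta+2wr$.

\textbf{Step 5: the force.} There are four regions.

\emph{Region I: $-h\le y\le0$.} At scales $(1,h,1)$ in $(\theta,y,t)$ we have $u^\theta=O(A)$ and $u^y=O(Ah)$. By \eqref{eq:Pf}, $\sS-P_f\Id=O(A^2h)$. Hence $F=O(A^2)$.

\emph{Region II: $0\le y\le\eta$.} Here $\sS'=P_f\Id$ and $u^\theta=u_f^\theta$. By \eqref{eq:uf}, $u^y=u_f^y+O(Ah)$ at scales $(1,A^{-2},1)$. By \eqref{eq:Bern}, $F=\mathcal N(u)-\mathcal N(u_f)=O(A^2h)$.

\emph{Region III: $0\le Y\le\varrho$.} We use the coordinates $(\theta_1,\theta_2,Y,t)$ and the scales $(r,1,\varrho,1)$. By \eqref{eq:u}, the velocity across the level sets of $Y$ is
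\[
\mathsf n:=u^y-\partial_t\eta-u^\theta\cdot\partial_\theta\eta=-\partial_t\eta-\dv_\theta\int_{-\infty}^{\eta+Y}u^\theta\,dy .
\]
The last integral differs from the one in \eqref{eq:kin} by $O(A\varrho)$. Also $A^{-2}b=O(A\varrho/r)$, because $\varrho\approx A^{-3}$ on the support of $b$. Thus $\mathsf n=O(A\varrho/r)$ and $u=O(A)$. It follows that
\[
\mathcal N(u)=(\partial_t+u^\theta\cdot\partial_\theta+\mathsf n\,\partial_Y)u+u\cdot\nabla V=O(A^2/r).
\]
Moreover $\sS'=P_f\Id+H_2(\sS+\mathsf M-P_f\Id)$. The last bracket vanishes at $Y=0$ and is $Y\,O(A^2)$, so $\dv\sS'=O(A^2)$. Hence $F=O(A^2/r)$.

\emph{Region IV: $\varrho\le Y\le2wr$.} At scales $(wr,w,wr,1)$, by \eqref{eq:Gbounds},
\[
u=O\bigl(\mu^C(A^{-2}/r+A^{-1})\bigr),\qquad F=\mathcal N(u)+\dv\bigl((1-H_3)\mathsf M\bigr).
\]
Using \eqref{eq:mismatch} and $r\ge A^{-3}$, we get $F=O(\mu^CA^{-1}r^{-2})$.

\textbf{Step 6: switching on and off.} Let $\chi(t)$ be a cutoff equal to $1$ near $[-\frac34,\frac34]$ and supported in $(-\frac45,\frac45)$. Replace $u$ by $\chi u$ and $\sS'$ by $\chi\sS'+(1-\chi)\sS$, and accordingly $R^\flat$ by $\chi R^\flat+(1-\chi)R^\circ$. Where $\chi\ne1$ we have $\Theta=0$, $\eta=h$, and $\sS$ is smooth. The force becomes
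\[
\chi F+\dot\chi\,u+(\chi^2-\chi)\,u\cdot\nabla u .
\]
The new terms obey the bounds of Step 5 in Regions I, III and IV. In Region II they are $O(A^2)$, and at these times that region has thickness $h$. We keep the names $u,\sS',R^\flat,F$.

\textbf{Step 7: the stress.} Subtracting \eqref{eq:sheet}, we see that $F$ is the Eulerian time derivative of $u$ plus the divergence of a compactly supported symmetric tensor-valued measure. Since $u$ has zero momentum and angular momentum, $F$ has zero total force and torque. Let $\mathcal R$ be the operator of Lemma~\ref{lem:antidiv}, with the profile $\mathsf b$ of Step 4, and put
\[
R'=R^\flat+\mathcal RF .
\]
Then $(V+u,P',R')$ is a smooth solution of \eqref{eq:ER}, and it equals $(V,P,R^\circ)$ outside $\mathcal W$.

On $\mathcal W$ define
\[
\Lambda=\mu^CA^2h\quad\text{if }Y\le0,\qquad\quad\Lambda=\mu^C\Bigl(\frac{A^2\min(a,\varrho)}r+\frac a{Ar^2}\Bigr)\quad\text{if }Y\ge0,
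\]
where $C$ may increase from line to line. We claim that $\mathcal RF=O(\Lambda)$. For $Y\ge0$ the scales in this claim are $(wr,w,a,1)$ in $(\theta_1,\theta_2,Y,t)$. For $Y\le0$ they are those of Regions I and II, with $y$-scale $h$ when $\eta=h$. Each of these scales is constant in $\theta_2$ and $t$, so integration in $y$ and $\theta_1$ preserves them.

Consider the first application of \eqref{eq:D}, which defines the tensor $Q$. By Steps 5 and 6, $\int F\,dy=O(\mu^CA^{-1}/r)$. By \eqref{eq:Gbounds}, the tangential component $Q^\theta$ is $O(\mu^CA^{-1}/r)$, and its $\theta$-divergence is $O(\mu^CA^{-1}r^{-2})$. Both are supported in the band, where $a\approx wr$. The normal component $Q^y$ is an integral from below. Regions I and II contribute $O(A^2h)$ to it, Region III contributes $O(A^2\min(a,\varrho)/r)$, and Region IV contributes $O(\mu^CA^{-1}a/r^2)$. Hence $Q=O(\Lambda)$.

The second application is to the antisymmetric part $\Omega=O(\Lambda)$ of $Q$, and defines $Z$. Now $\int\Omega\,dy=O(\mu^CA^{-1})$. By the second bound in \eqref{eq:Gbounds}, $Z^\theta=O(\mu^CA^{-1})$. It is supported in the band, so its gradient is $O(\Lambda)$. Therefore $\partial_yZ^y=\Omega-\dv_\theta Z^\theta=O(\Lambda)$. Integrating, $Z^y=O(\mu^Ch)$ for $Y\le0$, and $Z^y=O(\mu^Ch+a\Lambda)$ for $Y\ge0$. Its derivatives in $\theta$, taken at fixed $y$ in the first case and at fixed $Y$ in the second, are $O(\Lambda)$, because $a\les r$. Since $\partial_\theta\eta=O(1)$, we conclude that $\nabla Z=O(\Lambda)$. This proves the claim.

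It remains to compare with \eqref{eq:layerbounds}. On $\mathcal W\cap\{Y\ge0\}$ we have $\hat r\approx r$ and $\hat\varrho\approx\varrho$. In Regions I--III we have $a\les\hat\varrho$, so $U_*\gtrsim\mu^{C_0/2}A$. Hence, for $C_0$ large, $\Lambda\les U_*^2a/\hat r$ and $u=O(U_*)$.

By \eqref{eq:Rcirc}, $R^\flat=O(\mu^{-1}a)$ for $Y\le wr$. For $Y\ge wr$ we have $R^\flat=O(\mu^{-1}a+A^{-2})$, and there $U_*^2a/\hat r\gtrsim A^{-1}$.

Finally, all the spatial scales used above are $\gtrsim\sy$ in their regions. Passing from $Y$ to $y$ preserves this, as $\partial_\theta\eta=O(1)$. It changes the time scale to $\min(1,A^2\sy)\gtrsim\mu\sy$, as $\partial_t\eta=O(A^{-2})$.
\end{proof}

\section{Proof of the main inductive proposition}\label{sec:gauge}

Apply Proposition~\ref{prop:units}, rewrite each unit by Lemma~\ref{lem:stair}, and apply Proposition~\ref{prop:layer} in every collar. The result is a smooth subsolution $(v',R')$ with the required support in time. In each cell chart, $v'-v$ and its gradient are bounded by a fixed power of $1/\eps$. This gives the bounds on $v'-v$, with $C_*$ depending on $\eps$. It remains to construct the gauge and estimate its costs.

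\subsection{The new gauge}
In the original variables, define
\[
\ssl_0=\frac{\sigma\ell}\mu,\qquad U_0=\frac{\ell}{\eps\mu\tau}.
\]
In a cell chart, $\ssl_0\approx\sigma/\mu$ and $U_0\approx\mu^{-1}$, so $\ssl_0/U_0\approx\sigma$. In unit coordinates, $\mu^{-2}\le\ssl_0\le w$ and $U_0\approx\mu^{-1}$. Outside the collars we take $(\ssl,U,\Pi)=(\ssl_0,U_0,U_0^2)$. In a collar we take, in unit coordinates,
\begin{equation}\label{eq:triple}
\ssl=\min(\ssl_0,\sy),\qquad U=\max(U_0,U_*),\qquad\Pi=U^2\min\Bigl(1,\frac a{\min(\hat r,\ssl_0)}\Bigr).
\end{equation}
Where $a\ge\ssl_0$ we have $U_*^2\les\mu^{C_0+2}A^{-1}\ll U_0^2$. There the two definitions agree. This includes all points with $|y|\ge2w$ or $|t|\ge0.85$, so the functions are continuous.

We check the hypotheses of Lemma~\ref{lem:control}. Outside the collars, $v'=V=O(\eps)$ at scale $\eps^N$ in cell charts. The stress $R'$ is $O(\mu^{-2})$: inside the tubes at scales $(1,\mu^{-1},1)$ in material unit coordinates, and elsewhere at scale $\eps^N$. Since $\sigma\le\eps^N$, the hypotheses hold there by \eqref{eq:shrink}.

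In a collar, the functions $a,\sy,\hat r$ have spatial Lipschitz constants $\les1$, and their derivatives $D_t$ are $\les\mu^{-1}\approx U_0$. Also $\hat r\ge\sy$, and $a\approx\sy$ wherever $a$ is not locally constant. So the logarithms of $\ssl,U,\Pi$ have spatial gradients $\les1/\ssl$ and derivatives $D_t$ of size $\les U/\ssl$. Consider a material box whose sides are a small multiple of $\ssl$ in space and of $\ssl/U$ in time. On it, $\ssl,U,\Pi$ vary by bounded factors. By \eqref{eq:layerbounds} and $\ssl/U\les\mu\sy$, we have $u=O(U)$ and $R'=O(\Pi)$ at the scales of the box. In particular, the trajectory of $v'$ through the center of the box stays in it for a time $\approx\ssl/U$. Together with \eqref{eq:shrink} for $V$, this verifies the hypotheses.

Lemma~\ref{lem:control} gives a gauge $(\ell',\tau')$, and $\tau'\le\ssl_0/U_0=\eps\sigma\tau\le\tau/2$.

\subsection{The Sobolev cost}
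By \eqref{eq:density} we must integrate $\mathsf e=\ssl^{-2\beta}U^{2\beta}\Pi^{1-\beta}$. Let $\mathsf e_0=\ssl_0^{-2\beta}U_0^2$. In the original variables,
\begin{equation}\label{eq:base}
\mathsf e_0=\eps^{-2}\sigma^{-2\beta}\mu^{2\beta-2}\,\ell^{2-2\beta}\tau^{-2}=\eps^{-2}\sigma^{12-14\beta}\,\ell^{2-2\beta}\tau^{-2}\le\eps\,\ell^{2-2\beta}\tau^{-2}.
\end{equation}
We have $\mathsf e=\mathsf e_0$ except on the parts of the collars where $a\le\ssl_0$. Fix a time and a collar, and work in unit coordinates. On such a part,
\[
\mathsf e\les(U_0^2+U_*^2)\,\sy^{-2\beta}a^{1-\beta}\min(\hat r,\ssl_0)^{\beta-1}.
\]

Suppose first that $\mathsf d=0$ and $0\le y\le\eta$. Then $a=h$ and $U^2\les\mu^CA^2$. Since $\int r^{\beta-1}d\theta\les1$, this set contributes at most
\[
\mu^CA^2\bigl(h^{1-\beta}+h^{2-3\beta}\bigr)\log A\les\mu^CA^{-1}.
\]

Everywhere else $a\approx\sy$. The integrand is then bounded by decreasing functions of $a$, so we may integrate in $a$ instead of $y$. The term $U_0^2$ contributes
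\[
U_0^2\int_0^{\ssl_0}a^{1-3\beta}\,da\int\min(r,\ssl_0)^{\beta-1}\,d\theta\les\ssl_0\,\mathsf e_0,
\]
where we used $\beta<2/3$. The term $U_*^2$ contributes at most $\mu^C(I_1+I_2)$. Using $1/3<\beta<2/3$ and $k(2-3\beta)=6$,
\begin{align*}
I_1&=A^2\iint_0^\infty\frac{\varrho\,a^{1-3\beta}}{a+\varrho}\,r^{\beta-1}\,da\,d\theta\les A^2\int\varrho^{2-3\beta}r^{\beta-1}\,d\theta\les A^{-4}+A^{9\beta-4}L^\beta,\\
I_2&=A^{-1}\iint_0^\infty a^{1-3\beta}(r+a)^{\beta-2}\,da\,d\theta\les A^{-1}\int r^{-2\beta}\,d\theta\les A^{-1}\bigl(1+L^{1-2\beta}\bigr)\log A .
\end{align*}
By the choice of $l$ in Section~\ref{sec:param}, both are $\les A^{-\gamma_0}\log A$.

A unit contains $\les\mu$ collars, and in unit coordinates $\mu\ssl_0\les1$ and $\mathsf e_0\gtrsim\mu^{-2}$. By \eqref{eq:Alarge}, the integral of $\mathsf e$ over a time slice of the unit is therefore bounded by a constant times that of $\mathsf e_0$. The units are disjoint, so \eqref{eq:base} gives $\mathcal E'\les\eps\,\mathcal E$.

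\subsection{The Lebesgue cost}
In a collar, $U_*^2a\les\mu^{C_0}A^{-1}$. Hence $\Pi\le U_0^2+\mu^C(A\hat r)^{-1}$. For $p\ge4$,
\[
\|(A\hat r)^{-1/2}\|_{L^p(\text{collar})}\les A^{-1/2}L^{2/p-1/2}\log A\le A^{-\gamma_0}\log A .
\]
By \eqref{eq:Alarge}, the $L^p$ norm of $\sqrt\Pi$ on a time slice of a unit is bounded by a constant times that of $U_0$. Therefore $\mathcal F'\les\mathcal F/(\eps\mu)\le\eps\mathcal F$.

For $\eps$ small, both costs are at least halved. This proves Proposition~\ref{prop:main}. \qed

\section{Parameters}\label{sec:param}

The parameters are chosen in the following order.
\begin{enumerate}
\item Condition \eqref{eq:range} is equivalent to $(9-4/\beta)(1-4/p)<1$, and $0<9-4/\beta<3$. So we can fix $l$ with
\[
9-4/\beta<l<3,\qquad l(1-4/p)<1 .
\]
Then $l(2\beta-1)<1$ as well. Let $k=6/(2-3\beta)>9$ and
\[
\gamma_0=\min\bigl\{1,\ 3-l,\ l\beta+4-9\beta,\ 1-l(2\beta-1),\ \tfrac12\bigl(1-l(1-4/p)\bigr)\bigr\}>0 .
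\]
\item The integer $N$ is given by Proposition~\ref{prop:units}, and $C_0$ by Step 7 of Proposition~\ref{prop:layer}. All losses $\mu^C$ come from a fixed number of factors $w^{-1}$, $\ssl_0^{-1}$ and $\log A\le\mu$, and none arises inside an iteration of order $n$. So their exponents are absolute.
\item We take $\mathsf a$ so large that, for all these exponents,
\begin{equation}\label{eq:Alarge}
\mu^CA^{-\gamma_0}\le\mu^{-4}.
\end{equation}
This also gives $wL\ge\mu A^{-3}$ and $A^{-2}\ll\ssl_0$ in unit coordinates.
\item We take $n$ so large that $\eps^n\le h^2$.
\item The implicit constants are now fixed, and they depend only on $d,\beta,p$. We choose $\eps$ small in terms of them. This determines $C_*$.
\end{enumerate}

\appendix
\section{Auxiliary lemmas}

\subsection{Gevrey calculus}
\begin{lemma}\label{lem:Gevrey}
Bounds of the form \eqref{eq:O} are preserved by sums, by products, and by differentiation, which costs the inverse of the corresponding scale. For $O(1)$ maps they are preserved by composition, by inversion when the differential is uniformly invertible, and by taking the flow for a bounded time. Parameters are allowed. If the $O(1)$ input of one of these operations changes by $O(M)$, with $M\le1$, then the output changes by $O(M)$. For any set there is a cutoff which equals $1$ on it, is supported in its $\kappa$-neighborhood, and is $O(1)$ at scale $\kappa$.
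\end{lemma}

These are the standard stability properties of the Gevrey class of order two, see \cite{RS}. They are applied after rescaling the variables near each point. The statement on differences follows by treating the parameter of the linear interpolation between the two inputs as an extra variable with scale $1/M$.

\subsection{Small divisors}
Inverses below are normalized to have zero mean.

\begin{lemma}\label{lem:divisors}
\begin{enumerate}
\item If $g=O(M)$ has zero mean on $\Sa$, then $(\omega\cdot\partial_\theta)^{-1}g=O(M)$. If $g=O(M)$ on $\R^{d+1}/\mathcal L$ has zero mean in $\xi'$, then $(\Delta_{\xi'}\partial_{\xi_0})^{-1}g=O(M)$. Parameters with any constant scales are allowed.
\item If $g=O(M/r)$ at scales $(r,1,1)$ in $(\theta_1,\theta_2,t)$ and $g$ has zero mean on $\Sa$, then $(\omega\cdot\partial_\theta)^{-1}g=O(M\log A)$ at the same scales.
\end{enumerate}
\end{lemma}

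\begin{proof}
The characters of $\R^{d+1}/\mathcal L$ are $e^{2\pi i(j\cdot\xi'+\nu\xi_0)}$, with $j\in\Z^d$ and $\nu+j\cdot\varpi\in\Z$. So $|\nu|\gtrsim|j|^{-d-1}$ when $j\ne0$. Both inverses in (1) are thus Fourier multipliers of polynomial growth. They commute with derivatives and lose a fixed number of them, which proves (1).

For (2), note that $\int r^{-1}d\theta_1\les\log A$. If $d=2$, integrate. If $d=3$, a solution is
\[
f(\theta)=f_1(\theta_2-\omega_2\theta_1)+\int_0^{\theta_1}g\bigl(s,\theta_2-\omega_2(\theta_1-s)\bigr)\,ds .
\]
It is periodic when $f_1(\theta_2)-f_1(\theta_2-\omega_2)$ equals the integral at $\theta_1=1$. That integral has zero mean and is $O(M\log A)$ at scale $1$. Since $\omega_2$ is Diophantine, Fourier series give $f_1=O(M\log A)$. This bounds the derivatives of $f$ in $\theta_2$ and $t$. Those in $\theta_1$ follow from $\partial_1f=g-\omega_2\partial_2f$.
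\end{proof}

\subsection{Inversion of the divergence}\label{sec:antidiv}
For $g$ of zero mean on $\Sa$ we define a field $\mathcal Gg$ with $\dv_\theta\mathcal Gg=g$. If $d=2$, let $\mathcal Gg=\int_0^{\theta_1}g$. If $d=3$, let $\langle g\rangle=\int g\,d\theta_1$, let $\chi_*(\theta_1)$ be a fixed bump of integral one supported near $\theta_1=\frac12$, and put
\[
\mathcal Gg=\Bigl(\int_0^{\theta_1}\bigl(g-\chi_*\langle g\rangle\bigr)\,d\theta_1',\ \ \chi_*\int_0^{\theta_2}\langle g\rangle\,d\theta_2'\Bigr).
\]
Taking $\theta_1\in[-\frac12,\frac12]$, we see directly that at scales $(r,1,1)$ or $(wr,w,1)$
\begin{equation}\label{eq:Gbounds}
g=O(M/r)\ \Longrightarrow\ \mathcal Gg=O(M\log A),\qquad\quad g=O(M)\ \Longrightarrow\ \mathcal Gg=O(Mr).
\end{equation}

Let $x=\X(\theta,y)$ be coordinates on a tube, with $dx=J\,d\theta\,dy$. Let $\mathsf b(\theta,y)$ be compactly supported in the tube, with $\int\mathsf b\,dy=1$. For a compactly supported scalar $f$ of zero integral, put
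\begin{equation}\label{eq:D}
Q^\theta=\mathsf b\;\mathcal G\!\int Jf\,dy,\qquad Q^y=\int_{-\infty}^y\bigl(Jf-\dv_\theta Q^\theta\bigr)\,dy',\qquad\mathcal Bf=J^{-1}\bigl(Q^\theta\cdot\partial_\theta\X+Q^y\partial_y\X\bigr).
\end{equation}
Then $\dv\mathcal Bf=f$. The $y$-integral of $Jf-\dv_\theta Q^\theta$ vanishes. So $\mathcal Bf$ is supported between any two graphs over $\Sa$ which enclose the supports of $f$ and $\mathsf b$.

\begin{lemma}\label{lem:antidiv}
Let $F$ be compactly supported in the tube, with $\int F\,dx=0$ and $\int(x_iF^j-x_jF^i)\,dx=0$ for all $i,j$. In Cartesian components, define
\[
Q^{ij}=(\mathcal BF^i)^j,\qquad\Omega^{ij}=\tfrac12(Q^{ij}-Q^{ji}),\qquad Z^{ijm}=(\mathcal B\Omega^{ij})^m,
\]
\[
(\mathcal RF)^{ij}=\tfrac12(Q^{ij}+Q^{ji})+\partial_m\bigl(Z^{imj}+Z^{jmi}\bigr).
\]
Then $\mathcal RF$ is symmetric, satisfies $\dv\mathcal RF=F$, and has the support property of $\mathcal B$.
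\end{lemma}

\begin{proof}
Integration by parts and the torque condition give $\int\Omega^{ij}dx=0$, so $Z$ is well defined. It is antisymmetric in its first two indices. Hence $\partial_j\partial_mZ^{jmi}=0$, while $\partial_j\partial_mZ^{imj}=\partial_m\Omega^{im}$. Therefore $\partial_j(\mathcal RF)^{ij}=\partial_jQ^{ij}=F^i$.
\end{proof}

\end{document}
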